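# On the Smoothed Complexity of Wolfe's Algorithm and Other Active-Set Methods

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that Wolfe's algorithm for the minimum-norm point of a polytope has polynomial smoothed complexity. This answers a question of De Loera, Haddock and Rademacher. The bound is on the expected number of iterations until the *exact* optimum is reached. It holds from every starting configuration and requires only a bound $\phi$ on the marginal densities of the input points. It covers Wolfe's original greedy insertion rule, as well as random and cyclic insertion. For Gaussian noise and the greedy rule, the dependence on the number of points is polylogarithmic. We also show that without noise the greedy rule can take exponentially many iterations.

The proof adapts the approach of Giannakopoulos, Grosz and Melissourgos to smoothed local search, which controls all possible steps at once by grouping them into clusters. We cluster the states of an algorithm by the constraints that they violate. This gives a black-box theorem, which also yields polynomial smoothed bounds for the Lawson–Hanson algorithm, the Goldfarb–Idnani algorithm, and farthest-point pivoting for smallest enclosing balls.

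## 1 Introduction

Active-set methods are the counterpart of the simplex method in quadratic programming. They keep a small set of constraints, solve the problem restricted to that set, and exchange constraints until none is violated. A basic example is the algorithm of Wolfe [Wol76], which finds the point of least Euclidean norm in the convex hull of $n$ points in $\mathbb R^d$. It underlies one of the fastest practical methods for submodular minimization [FI11]. Its close relatives, due to Lawson and Hanson [LH74] and to Goldfarb and Idnani [GI83], are standard routines for nonnegative least squares and for strictly convex quadratic programs.

The known guarantees are far from the observed speed. Wolfe proved finite termination. Chakrabarty, Jain and Kothari [CJK14] proved a sublinear convergence rate, which gives pseudo-polynomial bounds. Lacoste-Julien and Jaggi [LJ15] proved a linear rate governed by the *pyramidal width* of the polytope. De Loera, Haddock and Rademacher [DHR20] then showed that the algorithm takes exponential time if it always inserts the violated point of least norm. They asked whether other insertion rules are also exponential, and how the algorithm behaves on random data and under smoothed analysis.

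Smoothed analysis [ST04] measures the expected running time on an adversarial input after a small random perturbation. For pivoting algorithms, its main successes concern *parametric* rules, such as the shadow-vertex rule [ST04, BH25] and the Lasso homotopy [LS18]; see also [BBHK26]. Under such rules one can tell whether a basis is visited without following the run. Wolfe's algorithm has no such description. Rademacher and Shu [RS22] examined the natural alternative, a smoothed bound on the pyramidal width. They found that it and several related condition measures are exponentially small already for Gaussian polytopes. Local convergence rates for Frank–Wolfe methods [GM86, Gar20] avoid these global measures, but they concern approximate solutions and depend on instance-specific margins. We know of no earlier polynomial bound on the expected number of iterations of Wolfe's algorithm, even for independent standard Gaussian points.

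Our starting point is the work of Giannakopoulos, Grosz and Melissourgos [GGM22] on combinatorial local search. Their analysis never follows a run. It covers the exponentially many transitions by clusters, each depending on a small *core* of random inputs. Anti-concentration and a union bound over the clusters then show that every step makes substantial progress, and the range of the objective bounds the number of steps.

Their theorem needs an objective that is linear in the random data, so it does not apply here. We show that the method does, with a different notion of core.

### 1.1 Our Results and Outline

In Section 2 we define an abstract class of active-set problems. The core of a state is the set of constraints that it violates.

Section 3 contains our black-box tool, Theorem 3.1. A state is determined by the data *outside* its core, so the data inside the core supply independent randomness. There are $\binom nk$ cores of size $k$, and the probability that all $k$ violations are at most $\delta$ is at most $(\phi\delta)^k$. Hence, for $\delta=1/(n\phi)$, the expected number of non-optimal states without a large violation is less than two.

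In Section 4 we apply the tool to Wolfe's algorithm. For points of norm at most $R$, Wolfe's greedy rule needs
$$O\big(n^2\phi^2R^2\,(d\log n+\log(2+\phi R))\big)$$
iterations in expectation (Theorem 4.1). Random and cyclic insertion are also polynomial. Under Gaussian noise of standard deviation $\sigma$, the greedy bound becomes polynomial in $d$, $\log n$ and $1/\sigma$ (Theorem 4.3). We complement these results with an exponential worst-case lower bound for the same rule (Theorem 4.4), which addresses the question of [DHR20] on other insertion rules.

Section 5 treats nonnegative least squares, strictly convex quadratic programming and smallest enclosing balls.

Several ingredients have a history. Identifying a basis by its violators is standard in the theory of random sampling and LP-type problems [CS89, Mat95]. Deleting one random input to bound its slack at the *optimum* is familiar from smoothed analysis [ST03, BV06]; we apply this to all states simultaneously. The proof of Theorem 4.3 compares nearly feasible bases with feasible ones, in the manner of the slack estimates of [ST04, BH25].

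## 2 Smoothed Active-Set Problems

We write $[n]=\{1,\dots,n\}$ and assume $n\ge2$. Norms are Euclidean, and all maps are assumed measurable.

**Active-set problems.** An instance consists of *items* $\omega_1,\dots,\omega_n$, such as points or constraints. The problem specifies:

- A *violation* $\operatorname{viol}(z,\omega)\in\mathbb R$ for every candidate solution $z$ and item $\omega$.
- For every $V\subseteq[n]$, a candidate $z_V$ that depends only on the items $(\omega_j)_{j\notin V}$. It is allowed to be undefined. In our applications it is the optimum after the items in $V$ are deleted.
- For every instance, a finite set of candidates called *states*.

The *core* and the *largest violation* of a state $z$ are
$$\operatorname{core}(z)=\{j\in[n]:\operatorname{viol}(z,\omega_j)>0\},\qquad v(z)=\max_{j\in[n]}\operatorname{viol}(z,\omega_j).$$
A state is *optimal* if its core is empty. We require that every state satisfies
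$$z=z_{\operatorname{core}(z)}.\tag{1}$$

**Potentials.** A *potential* is a real function $\Psi$ on the non-optimal states, which may depend on the instance. Its *range* is $\Lambda=\max\Psi-\min\Psi$, or $0$ if all states are optimal. A *descent* is a sequence of non-optimal states along which $\Psi$ strictly decreases. A step $z\to z'$ of a descent is *productive* if
$$\Psi(z)-\Psi(z')\ge v(z)^2.$$

### 2.1 The Smoothed Model

**Definition 2.1.** An active-set problem is *$\phi$-smooth* if its items are independent and, for every fixed candidate $z$, every $j$ and every $\delta>0$,
$$\Pr[\,0<\operatorname{viol}(z,\omega_j)\le\delta\,]\le\phi\delta .$$

Our items will be random vectors. A random vector $p$ is *$\phi$-spread* if $u\cdot p$ has density at most $\phi$ for every unit vector $u$. A Gaussian with arbitrary mean and covariance $\sigma^2I$ is $1/(\sigma\sqrt{2\pi})$-spread. A vector with independent coordinates of density at most $\phi_0$ is $\sqrt2\phi_0$-spread [GGM22, Lemma 3.4].

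The distributions are chosen adversarially. The starting state, and any freedom left by the pivoting rule, may be chosen after the items are drawn.

## 3 Smoothed Analysis of Active-Set Methods

Let $X$ be the largest number of productive steps in any descent. Let $N_\delta$ be the number of states with $0<v(z)\le\delta$.

**Theorem 3.1.** *For every $\phi$-smooth active-set problem and every potential,*
$$\mathbb E[X]\le n^2\phi^2\,\mathbb E[\Lambda]+2 .$$

The proof rests on the following count.

**Lemma 3.2.** *For every $\delta>0$, we have $\mathbb E[N_\delta]\le(1+\phi\delta)^n-1$.*

*Proof.* For nonempty $V\subseteq[n]$, let $E_V$ be the event that $z_V$ is defined and
$$0<\operatorname{viol}(z_V,\omega_j)\le\delta\quad\text{for all }j\in V.$$
By (1), distinct states have distinct cores, and a state counted by $N_\delta$ with core $V$ forces $E_V$. Hence $N_\delta\le\sum_{V\ne\emptyset}\mathbf 1[E_V]$.

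Fix $V$ and condition on the items outside $V$. This fixes $z_V$, while the items in $V$ remain independent with their original distributions. Therefore $\Pr[E_V]\le(\phi\delta)^{|V|}$. Summing over nonempty $V$ gives the claim. ∎

*Proof of Theorem 3.1.* Fix a descent and $\delta>0$. Its states are distinct, so at most $N_\delta$ of its steps start at a state with $v(z)\le\delta$. Every other productive step lowers $\Psi$ by more than $\delta^2$, and no step raises $\Psi$. Thus
$$X\le \Lambda/\delta^2+N_\delta.\tag{2}$$
Take $\delta=1/(n\phi)$. Lemma 3.2 gives $\mathbb E[N_\delta]\le e-1<2$. ∎

An algorithm that performs $T$ iterations starts them at $T$ non-optimal states. If these form a descent in which all steps are productive, then $T\le X+1$.

Most of our potentials are logarithmic, and one estimate bounds their ranges. Its proof is in Appendix A.

**Lemma 3.3.** *Let $a_1,\dots,a_n\in\mathbb R^d$ be independent and $\phi$-spread, and let $b\in\mathbb R^d$ be fixed. Let $D\ge\max_j\|a_j\|$ be a random variable with $\mathbb E[D^4]\le R^4$. Let $\eta$ be the least distance from some $a_i$ to the linear span of at most $d-1$ vectors from $\{b\}\cup\{a_k:k\ne i\}$. Then $0<\eta\le D$ almost surely, and*
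$$\mathbb E\big[D^2\ln(2dD/\eta)\big]\le R^2L,\qquad\text{where}\quad L=\ln\big(4d(n+1)^d\phi R\big)+3 .$$

For the rest of the paper we abbreviate
$$\mathcal B=n^2\phi^2R^2L=O\big(n^2\phi^2R^2\,(d\log n+\log(2+\phi R))\big).$$

### 3.1 Limitations of Our Main Theorem

Lemma 3.2 provides a large violation at almost every non-optimal state. To benefit from it, an algorithm needs two properties.

1. It must not ignore a large violation for too long. Unlike the bounds of [GGM22], ours therefore do not cover every pivoting rule. In particular, we do not determine the smoothed complexity of the least-norm insertion rule used in [DHR20].
2. Repairing a large violation must give large progress. This holds for the strictly convex problems below. It fails for the simplex method, where a step can be blocked almost immediately.

## 4 Smoothed Analysis for Wolfe's Algorithm

Given $p_1,\dots,p_n\in\mathbb R^d$, the task is to find the point of least norm in their convex hull. A point $x$ of the hull is optimal if and only if $x\cdot p_j\ge\|x\|^2$ for all $j$. A point $p_j$ that fails this inequality is *violated* at $x$.

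For a nonempty set $S$ of input points, let $x_S$ be the point of least norm in the affine hull of $S$. Every $q$ in that affine hull satisfies $x_S\cdot q=\|x_S\|^2$. The set $S$ is a *corral* if it is affinely independent and $x_S$ lies in the relative interior of $\operatorname{conv}S$.

Wolfe's algorithm starts from a corral, traditionally the single input point of least norm. While some point is violated at $x=x_S$, it performs a *major cycle*:

1. Add a violated point $p$ to $S$, and set $z=x$.
2. *(Minor cycle.)* Let $y=x_S$. Move $z$ along the segment towards $y$, as far as possible within $\operatorname{conv}S$. Delete from $S$ all points whose barycentric coordinate in $z$ is zero.
3. If $z\ne y$, return to step 2. Otherwise $S$ is the next corral.

We recall why this works [Wol76]. The old corral lies in the hyperplane $\{q:x\cdot q=\|x\|^2\}$ and $p$ does not, so the enlarged set is affinely independent. Its affine minimizer $y$ satisfies $\|y\|<\|x\|$. Hence $x\cdot y<\|x\|^2$, and $p$ has a positive coordinate in $y$. The first move therefore has positive length. From then on $\|z\|<\|x\|$, so $z$ stays outside the affine hull of the old corral. Consequently, *the point $p$ is not deleted during its own major cycle*.

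Every minor cycle except the last one of its major cycle deletes a point. So any $m$ consecutive major cycles contain at most $2m+d$ minor cycles. Each minor cycle solves one linear system, and it suffices to count major cycles.

The choice of $p$ is made by an *insertion rule*. We consider three kinds.

- **Greedy.** For $0<\gamma\le1$, a *$\gamma$-greedy* rule inserts a point for which $\|x\|^2-x\cdot p$ is at least $\gamma$ times its maximum. Wolfe's original rule, called *linopt* in [DHR20], is the case $\gamma=1$.
- **Random.** A violated point is chosen uniformly at random.
- **Fair.** A rule is *$m$-fair* if no point is violated at $m+1$ consecutive corrals of a run. Scanning the points cyclically is $n$-fair.

### 4.1 Minimum-Norm Points as an Active-Set Problem

The items are the input points, and the states are the points $x_S$ of corrals $S$. Define
$$\operatorname{viol}(x,p)=\|x\|-\frac{x\cdot p}{\|x\|}\quad(x\neq0),\qquad \operatorname{viol}(0,p)=0 .$$
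For $V\ne[n]$, let $z_V$ be the point of least norm in $\operatorname{conv}\{p_j:j\notin V\}$.

Suppose that $x_S$ has core $V$. No point of $S$ is violated, so $x_S$ belongs to $\operatorname{conv}\{p_j:j\notin V\}$. It also satisfies the optimality condition for this hull. This proves (1). If the points are independent and $\phi$-spread, the problem is $\phi$-smooth.

Let $D=\max_j\|p_j\|$, and define $\eta$ as in Lemma 3.3 with $b=0$. A non-optimal state $x_S$ is nonzero, so $|S|\le d$. Some point of $S$ thus has barycentric coordinate at least $1/d$. Projecting onto the orthogonal complement of the other points of $S$ gives
$$\eta/d\le\|x_S\|\le D.\tag{3}$$

### 4.2 Greedy, Random and Fair Insertion

**Theorem 4.1.** *Let $p_1,\dots,p_n\in\mathbb R^d$ be independent and $\phi$-spread, with $\mathbb E[\max_j\|p_j\|^4]\le R^4$. From any starting corral, Wolfe's algorithm reaches the exact optimum after an expected number of major cycles that is at most*

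- *$12\mathcal B/\gamma^2+3$ for every $\gamma$-greedy rule;*
- *$n(12\mathcal B+3)$ for the random rule;*
- *$m\big(18(2m+d)\mathcal B+3\big)$ for every $m$-fair rule.*

We need a progress estimate. Inequalities of this form appear in [CJK14, LJ15] for major cycles with few deletions. The version below holds for every major cycle.

**Lemma 4.2.** *Let $p$ be violated at the state $x$, and put $w=\operatorname{viol}(x,p)$.*

*(a) If the next major cycle inserts $p$ and ends at $x'$, then*
$$\|x'\|^2\le\|x\|^2\Big(1-\frac{w^2}{6D^2}\Big).$$

*(b) If the algorithm reaches, within $m$ major cycles, a state $x'$ at which $p$ is not violated, then*
$$\|x'\|^2\le\|x\|^2\Big(1-\frac{w^2}{9(2m+d)D^2}\Big).$$

*Proof.* Let $h(z)=z\cdot(z-p)$, so that $h(x)=w\|x\|$. The gradient of $h$ is $2z-p$, so $h$ is $3D$-Lipschitz on the convex hull of the input. During a minor cycle with target $y$, the moving point satisfies
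$$\|z\|^2=\|y\|^2+\|z-y\|^2.\tag{4}$$

(a) Throughout the major cycle, both $z$ and $p$ lie in the current affine hull. Hence $y\cdot(z-p)=0$, and
$$|h(z)|=|(z-y)\cdot(z-p)|\le2D\|z-y\|.$$
Parametrize the polygonal path of $z$ by arc length $s$. By (4),
$$\frac{d}{ds}\|z\|^2=-2\|z-y\|\le-\frac{|h(z)|}{D},\qquad\text{while}\qquad\Big|\frac d{ds}h(z)^2\Big|\le6D|h(z)| .$$
Therefore $\|z\|^2-h(z)^2/(6D^2)$ is nonincreasing along the path. At its end $h(x')=0$, because $p$ belongs to the new corral. This gives (a).

(b) Since $h(x')\le0$, we have $\|x-x'\|\ge w\|x\|/(3D)$. Consider a minor cycle that starts at distance $a$ from its target and moves a distance $\ell\le a$. By (4), it lowers $\|z\|^2$ by $a^2-(a-\ell)^2\ge\ell^2$. There are at most $2m+d$ minor cycles between $x$ and $x'$, and their lengths sum to at least $\|x-x'\|$. By Cauchy–Schwarz,
$$\|x\|^2-\|x'\|^2\ge\frac{\|x-x'\|^2}{2m+d}\ge\frac{w^2\|x\|^2}{9(2m+d)D^2}.\qquad∎$$

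*Proof of Theorem 4.1.* For a constant $c>0$, use the potential $\Psi(x)=cD^2\ln\|x\|$. By (3) and Lemma 3.3, $\mathbb E[\Lambda]\le cR^2L$. Theorem 3.1 then gives
$$\mathbb E[X]\le c\,\mathcal B+2 .$$
Let $x_0,\dots,x_{T-1}$ be the non-optimal states of a run. They form a descent.

*Greedy rules.* Take $c=12/\gamma^2$. The inserted point has violation at least $\gamma\,v(x_t)$. By Lemma 4.2(a) and $\ln(1-t)\le-t$, every step is productive. Hence $T\le X+1$.

*The random rule.* Take $c=12$, and let $T'$ count the major cycles that insert a most violated point. As before, $T'\le X+1$. Given the instance and the past, each major cycle is of this kind with probability at least $1/n$. Hence $\mathbb E[T]\le n\,\mathbb E[T']$.

*Fair rules.* Take $c=18(2m+d)$ and consider the descent $x_0,x_m,x_{2m},\dots$. A most violated point at $x_t$ ceases to be violated at one of the next $m$ corrals. By Lemma 4.2(b) and the monotonicity of the norm, every step of this descent is productive. Hence $\lfloor(T-1)/m\rfloor\le X$, which gives $T\le m(X+1)$. ∎

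### 4.3 Gaussian Perturbations

For Gaussian noise, a sharper count of $N_\delta$ removes the polynomial dependence on $n$.

**Theorem 4.3.** *Let $p_1,\dots,p_n$ be independent Gaussians with means in the unit ball and covariance $\sigma^2I$, where $0<\sigma\le1$. From any starting corral, the expected number of major cycles under Wolfe's greedy rule is*
$$O\Big((\sigma^{-2}+d+\log n)\;d^2\log^3n\;\big(d\log n+\log(1/\sigma)\big)\Big).$$

*Proof.* Let $\Phi$ be the standard normal distribution function. Put
$$c=2\big(1+\sqrt{2\ln n}\big),\qquad K=d\ln(n+1),\qquad \tau=\frac1{2c(K+1)} .$$
We use the following elementary estimate, verified in Appendix A:
$$\frac{\Phi'(t)}{\Phi(t)}\le-c\ln\Phi(t)+\frac1n\qquad\text{for all }t\in\mathbb R.\tag{5}$$

Fix a set $S$ of at most $d$ indices, and condition on the corresponding points. Suppose that they form a corral with $x_S\ne0$. The violations of the other points are then independent Gaussians of variance $\sigma^2$. So the probability that all of them are at most $\sigma s$ has the form
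$$G_S(s)=\prod_{j\notin S}\Phi(t_j+s)$$
for some real numbers $t_j$.

Let $F=-\ln G_S$. By (5), $-F'\le cF+1\le c(F+1)$, and therefore $F(0)+1\le(F(\tau)+1)e^{c\tau}$. If $F(\tau)\le K$, it follows that
$$F(0)-F(\tau)\le(K+1)(e^{c\tau}-1)\le2c\tau(K+1)=1.$$
Otherwise $G_S(\tau)<e^{-K}$. In both cases,
$$G_S(\tau)\le e\,G_S(0)+e^{-K}.$$

Now take expectations and sum over the at most $(n+1)^d=e^K$ sets $S$. The terms $G_S(0)$ add up to the expected number of optimal corrals with $x_S\neq0$. Almost surely there is at most one such corral. Indeed, all optimal corrals lie in the same hyperplane $\{q:x_S\cdot q=\|x_S\|^2\}$, and almost surely no point outside a corral lies in its hyperplane. Hence
$$\mathbb E[N_{\sigma\tau}]\le e+1.$$

Apply (2) with $\delta=\sigma\tau$ and $\Psi(x)=12D^2\ln\|x\|$. This gives
$$\mathbb E[T]\le\frac{12R^2L}{\sigma^2\tau^2}+e+2 .$$
Standard Gaussian tail bounds allow $R=O(1+\sigma\sqrt{d+\log n})$. Then $L=O(d\log n+\log(1/\sigma))$. Finally, $\tau^{-2}=O(d^2\log^3n)$. ∎

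These bounds depend on the perturbation: the same rule is exponential in the worst case.

**Theorem 4.4.** *For every $k\ge1$ there are $2k+2$ points in $\mathbb R^{k+2}$ on which Wolfe's algorithm, with the greedy rule and started from the input point of least norm, performs $2^k+k$ major cycles.*

The proof is in Appendix B. It places the points very close to a hyperplane, where the algorithm reproduces Dantzig's simplex rule on a Klee–Minty cube.

## 5 Further Applications

In each application we identify the states, check (1) and smoothness, and give a potential for which every step is productive.

### 5.1 Nonnegative Least Squares

The problem is to minimize $\|b-\sum_j\lambda_ja_j\|$ over $\lambda\ge0$. It includes deciding the feasibility of a linear program in standard form.

The algorithm of Lawson and Hanson [LH74] keeps a linearly independent set $S$ of columns whose least-squares coefficients are positive. Let $r$ be the corresponding residual. If $a_j\cdot r\le0$ for all $j$, it stops. Otherwise it begins an outer iteration by adding a column $a$ that maximizes $a\cdot r$. It then moves the coefficients towards the least-squares solution for the current set, deleting columns whose coefficients reach zero, until that solution is attained. As in Wolfe's algorithm, the norm of the residual drops at once, so $a$ is not deleted during this iteration.

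**Theorem 5.1.** *Let $b\in\mathbb R^d$ be fixed. Let the columns be independent and $\phi$-spread, with $\mathbb E[\max_j\|a_j\|^4]\le R^4$. The expected number of outer iterations of the Lawson–Hanson algorithm is at most $2\mathcal B+3$.*

*Proof.* The states are the residuals $r$ of the sets $S$ described above. Put $\operatorname{viol}(r,a)=a\cdot r/\|r\|$, with value $0$ at $r=0$. Let $z_V$ be the optimal residual for the columns outside $V$. The optimality conditions give (1), and the problem is $\phi$-smooth. Let $D=\max_j\|a_j\|$.

Consider an iteration from $r$ to $r'$ that adds $a$. The moving residual $z$ heads for the least-squares residual $y$ of the current set. Here $y$ is orthogonal to both $a$ and $z-y$. So (4) holds, and $|a\cdot z|\le D\|z-y\|$. In terms of arc length,
$$\frac d{ds}\|z\|^2\le-\frac{2|a\cdot z|}D,\qquad\Big|\frac d{ds}(a\cdot z)^2\Big|\le2D|a\cdot z|.$$
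Thus $\|z\|^2-(a\cdot z)^2/D^2$ is nonincreasing. Since $a\cdot r'=0$, we get
$$\|r'\|^2\le\|r\|^2\big(1-v(r)^2/D^2\big).$$
Every step is therefore productive for $\Psi(r)=2D^2\ln\|r\|$.

A non-optimal state has $|S|\le d-1$ and $\|r\|\le\|b\|$. If $\|r\|\le\|b\|/2$, then some coefficient satisfies $\lambda_i\ge\|b\|/(2dD)$. Projecting orthogonally to $b$ and to the other columns of $S$ then gives $\|r\|\ge\lambda_i\eta$. So in all cases $\|r\|\ge\|b\|\eta/(2dD)$, and $\Lambda\le2D^2\ln(2dD/\eta)$. Apply Lemma 3.3 and Theorem 3.1. ∎

### 5.2 Strictly Convex Quadratic Programming

After an affine change of variables, a strictly convex quadratic program reads
$$\min\|x\|^2\quad\text{subject to}\quad a_j\cdot x\ge b_j\quad(j\in[n]).$$
We measure $\phi$ and $R$ in these coordinates.

The dual method of Goldfarb and Idnani [GI83] keeps a set $S$ of tight constraints with linearly independent normals, and a point $x=\sum_{i\in S}u_ia_i$ with $u\ge0$. We consider the usual rule, which selects a violated constraint $j$ maximizing $b_j-a_j\cdot x$. An iteration raises the multiplier $u_j$ from zero. It maintains $x=u_ja_j+\sum_{i\in S}u_ia_i$, keeps the constraints in $S$ tight, and deletes a constraint whenever its multiplier would become negative. The iteration ends when constraint $j$ becomes tight and joins $S$. If this never happens, the program is infeasible and the method stops.

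**Theorem 5.2.** *Let the vectors $(a_j,b_j)\in\mathbb R^{d+1}$ be independent and $\phi$-spread, with $\mathbb E[\max_j\|(a_j,b_j)\|^4]\le R^4$. The expected number of iterations of the Goldfarb–Idnani method is at most $4\mathcal B+3$.*

*Proof.* The states are the points $x$ described above. Let $z_V$ be the optimum subject to the constraints outside $V$, if they are feasible. Put
$$\operatorname{viol}\big(x,(a,b)\big)=\frac{b-a\cdot x}{\sqrt{1+\|x\|^2}} .$$
The Karush–Kuhn–Tucker conditions give (1). The violation is the inner product of $(a,b)$ with a unit vector. Hence the problem is $\phi$-smooth, and $v(x)\le D:=\max_j\|(a_j,b_j)\|$.

Consider an iteration from $x$ to $x'$. The moving point $z$ satisfies $dz=w\,du_j$, where $w$ is the component of $a_j$ orthogonal to the normals currently in $S$. Let $t=a_j\cdot(z-x)$. Then $dt=\|w\|^2du_j\le D^2du_j$, so $u_j\ge t/D^2$. Moreover,
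$$d\|z\|^2=2\,z\cdot w\,du_j=2u_j\,dt\ge2t\,dt/D^2 .$$
Integrating up to $t=b_j-a_j\cdot x$ gives
$$1+\|x'\|^2\ge(1+\|x\|^2)\big(1+v(x)^2/D^2\big).$$
Since $\ln(1+s)\ge s/2$ on $[0,1]$, every step is productive for $\Psi(x)=-2D^2\ln(1+\|x\|^2)$.

Finally, $x=\sum_{i\in S}b_ia_i^*$, where $(a_i^*)$ is the basis dual to $(a_i)_{i\in S}$ in their span. With $\eta$ defined from the normals, $\|a_i^*\|\le1/\eta$. Hence $\|x\|\le dD/\eta$ and $\Lambda\le4D^2\ln(2dD/\eta)$. Apply Lemma 3.3 and Theorem 3.1. ∎

### 5.3 Smallest Enclosing Balls

Farthest-point pivoting [EH72, Gär99] keeps the smallest ball enclosing a set $S$ of at most $d+1$ input points. While some input point lies outside, it adds a point farthest from the centre, recomputes the ball, and reduces $S$ to a minimal set defining the new ball.

**Theorem 5.3.** *Let the coordinates of $n$ points in $[-1,1]^d$ be independent, with densities at most $\phi_0$. The expected number of iterations of farthest-point pivoting is at most $16n^2d^3\phi_0^2+3$.*

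*Proof.* A state is the smallest ball enclosing some nonempty subset of the points. For a ball with centre $c$ and radius $r$, let the violation of $p$ be $\|p-c\|-r$. Every state is the smallest ball enclosing the input points that it contains, which gives (1).

For a fixed ball $B$, the points with violation in $(0,\delta]$ lie in $(B+[-\delta,\delta]^d)\setminus B$. Form this Minkowski sum one coordinate at a time. By convexity, each stage adds length at most $2\delta$ on every line in that coordinate direction, and hence probability at most $2\phi_0\delta$. The problem is therefore $2d\phi_0$-smooth.

The progress estimate follows [BC03]. Suppose that an iteration changes $(c,r)$ to $(c',r')$. Let $t=\|c-c'\|$, and let $v$ be the largest violation. The centre $c$ lies in the convex hull of the points of $S$ on the old sphere. One of these points, $q$, thus satisfies $(q-c)\cdot(c'-c)\le0$, which gives $r'^2\ge r^2+t^2$. The inserted point gives $r'\ge r+v-t$. According as $t\ge v/2$ or $t<v/2$, one of these inequalities yields $r'^2-r^2\ge v^2/4$.

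Every step is thus productive for $\Psi=-4r^2$, whose range is at most $4d$. Apply Theorem 3.1. ∎

## 6 Conclusion and Open Problems

With its original insertion rule, Wolfe's algorithm is exponential in the worst case and polynomial under smoothed analysis. The upper bound comes from clustering states by their violated constraints, and the same count applies to several other classical active-set methods.

Three questions remain. The first is the smoothed complexity of fixed-priority rules, including least-norm insertion, which can postpone a large violation for a long time. The second concerns submodular base polytopes. Their vertices are strongly dependent, so Lemma 3.2 does not apply to them. The third is whether the quadratic dependence on $\phi$ and $1/\sigma$ is necessary.

## Appendix A: Omitted Proofs

### A.1 Proof of Lemma 3.3

Let $M=(n+1)^d$. There are at most $M$ choices of an index $i$ and a spanning set. Each span is a proper subspace and is independent of $a_i$. Projecting $a_i$ on a unit normal of the span shows that its distance from the span is at most $\varepsilon$ with probability at most $2\phi\varepsilon$. Hence
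$$\Pr[\eta\le\varepsilon]\le2M\phi\varepsilon .$$
In particular, $\eta>0$ almost surely. The empty spanning set shows that $\eta\le D$.

Let $Y=\max\{0,-\ln(2M\phi\eta)\}$. Then $\Pr[Y>t]\le e^{-t}$ for $t\geq0$, so $\mathbb E[Y^2]\le2$. Furthermore,
$$\ln(2dD/\eta)\le\ln(4dM\phi R)+D/R+Y .$$
The first term is nonnegative. Indeed, $\Pr[D\le1/(4\phi)]\le1/2$, so $4\phi R\ge2^{-1/4}$.

Multiply by $D^2$ and take expectations. The claim follows from $\mathbb E[D^2]\le R^2$, $\mathbb E[D^3]\le R^3$ and $\mathbb E[D^2Y]\le\sqrt2R^2$. ∎

### A.2 Proof of Inequality (5)

For $t\ge0$ we use the standard bounds
$$\Phi'(t)\le(t+1)(1-\Phi(t)),\qquad1-\Phi(t)\le\tfrac12e^{-t^2/2}.$$
Let $t_0=\sqrt{2\ln n}$. There are three cases.

- If $t\le0$, symmetry gives $\Phi'(t)/\Phi(t)\le|t|+1\le t^2+2\ln2\le-2\ln\Phi(t)$.
- If $0\le t\le t_0$, then $\Phi'(t)/\Phi(t)\le2(t_0+1)(1-\Phi(t))\le-c\ln\Phi(t)$.
- If $t\ge t_0$, then $\Phi'(t)/\Phi(t)\le2\Phi'(t_0)\le1/n$. ∎

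## Appendix B: Exponential Lower Bound for the Greedy Rule

We prove Theorem 4.4. We use the Klee–Minty program [KM72], in the form of [Chv83, Chapter 4]:
$$\max\sum_{j=1}^k10^{k-j}\xi_j\quad\text{subject to}\quad2\sum_{j<i}10^{i-j}\xi_j+\xi_i\le100^{i-1}\ \ (i\in[k]),\qquad\xi\ge0 .$$
Its feasible region is bounded, and every feasible basis is nondegenerate. From the slack basis, Dantzig's largest-coefficient rule makes $2^k-1$ pivots. There are no ties, since at every feasible basis the nonbasic reduced costs have absolute values $1,10,\dots,10^{k-1}$.

**The construction.** Add the redundant inequality $-C\sum_j\xi_j\le1/2$ as row $k+1$, with $C>0$ chosen below. Its slack is always positive, so the pivots do not change. With slack variables, write the program as
$$\min c\cdot w\quad\text{subject to}\quad\sum_{j=1}^{2k+1}w_jM_j=\beta,\qquad w\ge0 .$$
Here $\beta=(1,100,\dots,100^{k-1},1/2)$. The slack columns are unit vectors and have cost zero. We call the other columns *structural*. Choose $C$ so large that $\beta\cdot M_j<0$ for every structural column.

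Choose $U>2\|\beta\|$ larger than $\sum_jw_j$ for every feasible $w$. Put $M_0=0$ and $c_0=0$, and define
$$a_j=M_j-\beta/U,\qquad p_j=(a_j,\,1+\varepsilon c_j)\in\mathbb R^{k+2}\qquad(j=0,\dots,2k+1).$$
We impose finitely many conditions on $\varepsilon>0$, each valid for all sufficiently small values.

**The first $k+1$ major cycles.** We have $\|a_0\|<1/2<\|a_j\|$ for $j\ne0$, so the algorithm starts at $p_0$.

For $I\subseteq[k+1]$, let $\beta^I$ be $\beta$ with the coordinates in $I$ set to zero. The point $p_0$ and the slack points of the rows in $I$ form a corral. Its state is $x=(-\beta^I/U,\,1)$, with weight $\beta_i/U$ on the slack point of row $i$. At this state,
$$\|x\|^2-x\cdot p_j=x\cdot(p_0-p_j)=\beta^I\cdot M_j/U-\varepsilon c_j .$$
For the slack point of a row $i\notin I$, this equals $\beta_i/U$. As long as $k+1\notin I$, it is negative for every structural column, because the first $k$ entries of such a column are nonnegative.

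The greedy rule therefore inserts the slack points of rows $k,k-1,\dots,1,k+1$, in this order and without deletions.

**Feasible bases give corrals.** Let $B$ be a feasible basis with solution $w$, and put $\widehat B=B\cup\{0\}$. The points $a_j$, $j\in\widehat B$, form a simplex in $\mathbb R^{k+1}$. The origin has positive barycentric coordinates in it, namely $\lambda_j=w_j/U$ for $j\in B$ and $\lambda_0=1-\sum_jw_j/U$.

Let $\ell$ be the affine function with $\ell(a_j)=c_j$ for all $j\in\widehat B$. Then $\bar c_j=c_j-\ell(a_j)$ is the reduced cost of column $j$. The points $p_j$, $j\in\widehat B$, span the hyperplane
$$H=\{(a,h):h=1+\varepsilon\ell(a)\}.$$
Its point of least norm is $x=(0,1)+O(\varepsilon)$, with barycentric coordinates $\lambda+O(\varepsilon)$. So $\widehat B$ is a corral.

**The inserted point.** Let $h_x>0$ be the last coordinate of $x$. Since $(a_j,1+\varepsilon\ell(a_j))\in H$, we have
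$$\|x\|^2-x\cdot p_j=-\varepsilon h_x\bar c_j .$$
Thus the algorithm stops exactly when $B$ is optimal. Otherwise it inserts the column $j$ chosen by Dantzig's rule.

**The deleted point.** After the insertion, the affine hull is all of $\mathbb R^{k+2}$. The algorithm therefore moves along $z=(1-t)x$. The affine function $1+\varepsilon\ell(a)-h$ vanishes on $H$ and equals $\varepsilon|\bar c_j|$ at $p_j$. So the weight of $p_j$ in $z$ is
$$\theta=\frac{t\,(1+\varepsilon\ell(0))}{\varepsilon|\bar c_j|}.$$
Inside the convex hull we have $\theta\le1$, and hence $t=O(\varepsilon)$.

The first $k+1$ coordinates of $z$ remain $O(\varepsilon)$. So the weights on $\widehat B$ are $\lambda-\theta\mu+O(\varepsilon)$, where $\mu$ lists the barycentric coordinates of $a_j$ with respect to $(a_i)_{i\in\widehat B}$. Without the error term, these weights describe the simplex pivot with $w_j=U\theta$. By nondegeneracy and the choice of $U$, exactly one of them reaches zero first, namely that of the leaving variable. For small $\varepsilon$ the same holds with the error term.

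The remaining set is $\widehat{B'}$, where $B'$ is the next simplex basis. It is a corral, so the next minor cycle reaches its affine minimizer and ends the major cycle.

Each of the $2^k-1$ pivots thus corresponds to one major cycle. Together with the first $k+1$ cycles, this gives $2^k+k$. ∎
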